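\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
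\newcommand{\Scal}{\operatorname{Scal}}

\begin{document}

\title[Stability of naked singularities]{Stability of naked singularities for the spherically symmetric Einstein--Euler system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Building on work of Guo, Had\v zi\'c, Jang and Schrecker on Newtonian collapse, we show that the spherically symmetric Einstein--Euler equations with pressure law $P=\eps\varrho$, $0<\eps\ll1$, produce a globally naked singularity from an open set of smooth, asymptotically flat initial data. Near the singularity the solutions converge, up to and across the Cauchy horizon, to a single self-similar spacetime, the relativistic continuation of the Larson--Penston flow. This confirms, for small $\eps$, numerical predictions of Ori--Piran and Harada--Maeda. The naked singularity also survives small changes of the pressure law that destroy scale invariance. The method combines linear bounds for the Newtonian problem, whose eigenvalue equation degenerates at a sonic point, with a nonlinear damping estimate that absorbs the relativistic terms although they are of top order.
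\end{abstract}

\maketitle

\section{Introduction}

In general relativity, a self-gravitating perfect fluid with energy density $\varrho$, pressure $P$ and four-velocity $\bu$ is governed by the \emph{Einstein--Euler system}
\begin{equation}\label{EE}
\Ric-\tfrac12\Scal\,g=8\pi\big((\varrho+P)\,\bu\otimes\bu+Pg\big).
\end{equation}
For $P=\eps\varrho$ with $\eps$ small, Ori and Piran \cite{OP} found numerically a self-similar collapsing solution whose singularity can be seen from far away. Such solutions were constructed rigorously by Guo, Had\v zi\'c and Jang \cite{GHJ2}. Weak cosmic censorship, however, is a statement about \emph{generic} data \cite{Ch4}, so what matters is whether the naked singularity is stable. Simulations and numerical mode analysis \cite{OP,Ha,HM} indicate that in spherical symmetry it is. The purpose of this paper is to prove this.

We write $\varrho=\eps\rho/4\pi$ and $\rho=e^h$, and assume
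\begin{equation}\tag{S}\label{S}
P=\eps\,n(h)\,\varrho,\qquad \eps>0,\quad n\in C^\infty(\R),\qquad
\zeta:=\eps+\|n-1\|_{C^{N+4}(\R)}\ \text{ small},
\end{equation}
where the integer $N$ is fixed below. The Ori--Piran case is $n\equiv1$. Set
\[
c_1=1+\eps n,\qquad c_2=\frac{n+n'}{1+\eps n},\qquad
\alpha(h)=\exp\Big(-\eps\int_0^hc_2\Big).
\]
Let $r$ be the area radius, and take the slices $t=\mathrm{const}$ orthogonal to the fluid. Then
\begin{equation}\label{metric}
g=-\frac{\alpha^2}{\eps}dt^2+\frac{(dr-\alpha u\,dt)^2}{\Gamma^2}+r^2g_{S^2},\qquad
\Gamma^2=1+\eps\Big(u^2-\frac{2m}r\Big),
\end{equation}
the four-velocity is $\bu=\sqrt\eps(\alpha^{-1}\partial_t+u\partial_r)$, and $\eps m$ is the Hawking mass. In these variables \eqref{EE} is equivalent to the Misner--Sharp equations \cite{MS}
\begin{equation}\label{sys}
\begin{aligned}
h_t+\alpha\big(uh_r+c_1(u_r+2u/r)\big)&=0,\\
u_t+\alpha\big(uu_r+\Gamma^2c_2h_r+m/r^2+\eps n\rho r\big)&=0,\\
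m_t+\alpha c_1r^2\rho u&=0,
\end{aligned}
\end{equation}
together with the constraint
\begin{equation}\label{constraint}
m_r=r^2\rho,\qquad m=0\ \text{ at a regular center}.
\end{equation}
Since $\partial_r(\alpha c_1\rho)=\alpha\rho_r$, the first equation in \eqref{sys} reads $(r^2\rho)_t+(\alpha c_1r^2\rho u)_r=0$. Hence \eqref{sys} propagates \eqref{constraint}. Conversely, on slices with a regular center the third equation follows from the first and \eqref{constraint}. For $\eps=0$ and $n\equiv1$ we obtain the isothermal Euler--Poisson system.

\begin{remark}\label{rem:data}
The free data are the two functions $h$ and $u$ at $t=0$. We regard them as a radial function and a radial vector field $U=u\,x/r$ on $\R^3$, where $r=|x|$. If $(h,U)$ is smooth, so is $g$, including at the center. The initial slice has metric $\Gamma^{-2}dr^2+r^2g_{S^2}$ and, up to sign, principal curvatures $\sqrt\eps\,u_r$, $\sqrt\eps\,u/r$, $\sqrt\eps\,u/r$. It is therefore asymptotically flat, of finite mass, if $\rho=\cO(r^{-4})$ and $u=\cO(r^{-1})$ with the corresponding bounds on derivatives. The trace of \eqref{EE} gives
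\begin{equation}\label{scal}
\Scal=2\eps(1-3\eps n)\rho .
\end{equation}
\end{remark}

\subsection{Main results}
We begin with the two Newtonian results on which the paper rests. A solution of the Euler--Poisson system of the form $h=\bar H(y)-2\log(-t)$, $u=\bar u(y)$, $y=r/(-t)$, satisfies
\begin{equation}\label{LP}
v\bar H'+\bar u'+2\omega=0,\qquad v\bar u'+\bar H'+v\bar\rho=0,
\end{equation}
where we use the notation
\[
v=y+\bar u,\qquad \omega=v/y,\qquad \bar\rho=e^{\bar H},\qquad q=y^2\bar\rho .
\]
The first equation says that $(vq)'=q$, so that the enclosed mass is $vq$. The following solution was discovered by Larson \cite{La} and Penston \cite{Pe}.

\begin{proposition}[Guo--Had\v zi\'c--Jang \cite{GHJ1}]\label{prop:LP}
System \eqref{LP} has a real-analytic solution on $[0,\infty)$, with $\bar H$ even and $\bar u$ odd, such that
\begin{gather}
\omega(0)=\tfrac13,\qquad \tfrac13\le\omega<1,\tag{H1}\label{H1}\\
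v=1\text{ at exactly one point }y_*,\qquad 2<y_*<3,\qquad v'(y_*)=1-1/y_*.\tag{H2}\label{H2}
\end{gather}
\end{proposition}

Consider a linear perturbation of this flow that grows like $(-t)^{-\sigma}$ relative to it. As we recall in Section \ref{sec:spec}, the perturbation $\psi$ of the enclosed mass satisfies
\begin{equation}\label{mode}
\cP_0\psi-(\sigma-1)\cP_1\psi-(\sigma-1)^2\frac\psi q=0,
\end{equation}
where
\[
\cP_0\psi=\Big(\frac{1-v^2}q\,\psi'\Big)'+\frac\psi{y^2},\qquad
\cP_1\psi=\Big(\frac vq\,\psi\Big)'+\frac vq\,\psi' .
\]
A shift of the collapse time gives a solution with $\sigma=1$. The \emph{mode stability condition} excludes all others:
\begin{equation}\tag{D}\label{D}
\begin{minipage}[c]{4.2in}
If $\Real\sigma\ge0$ and \eqref{mode} has a nonzero solution that is analytic on $[0,\infty)$ and $\cO(y^3)$ at $y=0$, then $\sigma=1$.
\end{minipage}
\end{equation}

\begin{proposition}[Guo--Had\v zi\'c--Jang--Schrecker \cite{GHJS}]\label{prop:D}
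The Larson--Penston profile of Proposition \ref{prop:LP} satisfies \eqref{D}.
\end{proposition}

In \cite{GHJS} this is formulated for the Lagrangian displacement of the mass shells. For the mode above that displacement is $-\psi/q$, an odd analytic function of $y$, and \eqref{D} is the Eulerian form of their statement. Their proof is partly computer-assisted. We do not reprove it, and nothing else in this paper uses a computer.

We use the notion of naked singularity from \cite{Ch4,RS}. Let $\cN_0$ be the future light cone of the center of the initial slice, $L$ an affinely parametrized generator of $\cN_0$, and $\underline L$ the ingoing radial null vector with $g(L,\underline L)=-1$. A development of the data has \emph{incomplete future null infinity} if the null geodesics that leave $\cN_0$ with tangent $\underline L$ have affine lengths that stay bounded as the starting point tends to infinity. We measure perturbations of the data by
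\[
\|(h,U)\|_*=\sum_{j\le N}\sup_{\R^3}\,(1+r)^j\big(|\nabla^jh|+(1+r)|\nabla^jU|\big).
\]

\begin{theorem}\label{thm:main}
There exist an integer $N$, constants $\zeta_0,C>0$ and a smooth radial pair $(h_*,U_*)$ with the following property. Assume \eqref{S} with $\zeta\le\zeta_0$, and let $(h_0,U_0)$ be smooth radial data with
\[
\|(h_0,U_0)-(h_*,U_*)\|_*\le\zeta_0 .
\]
Then there are $T>0$, an increasing continuous function $t_\cN$ on $[0,\infty)$ with $t_\cN(0)=T$, and a smooth solution of \eqref{EE} with these data on a neighborhood $\cM$, in $\{t\ge0\}$, of $\{0\le t\le t_\cN(r)\}\setminus\{(T,0)\}$, such that:
\begin{enumerate}
\item[(i)] The initial slice is complete and asymptotically flat. On $\cM$ we have $2\eps m/r\le C\eps<1$, so no sphere of symmetry is trapped.
\item[(ii)] The center reaches $t=T$ in finite proper time, and $\Scal\to\infty$ along it.
\item[(iii)] $\cN=\{t=t_\cN(r),\ 0<r<\infty\}$ is an outgoing null hypersurface. On it, $C^{-1}\eps\le r^2\Scal\le C\eps$ for $r\le1$.
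\item[(iv)] $\cM_0=\{0\le t<t_\cN(r)\}$ is a globally hyperbolic development of the data. It has incomplete future null infinity, and so does every globally hyperbolic development that contains it.
\end{enumerate}
\end{theorem}

Thus weak cosmic censorship fails for this matter model on an open set of spherically symmetric data. For the linear pressure law we can also identify the singularity. Write $\bar W=(\bar H,\bar U)$ for the Larson--Penston profile, viewed as a radial pair on $\R^3$.

\begin{theorem}\label{thm:conv}
Let $n\equiv1$, $0<\eps\le\zeta_0$ and $b=(1-\eps)/(1+\eps)$. There are constants $c,C,\nu>0$, independent of $\eps$, and a $C^1$ solution $(h_\eps,u_\eps)$ of \eqref{sys}--\eqref{constraint} on $\{t<cr^b\}$ with
\[
h_\eps(\Lambda^bt,\Lambda r)=h_\eps(t,r)-2\log\Lambda,\qquad u_\eps(\Lambda^bt,\Lambda r)=u_\eps(t,r)\qquad(\Lambda>0),
\]
such that every solution in Theorem \ref{thm:main} satisfies
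\[
|h(t,r)-h_\eps(t-T,r)|+|u(t,r)-u_\eps(t-T,r)|\le C\big(r+|T-t|^{1/b}\big)^\nu
\]
on $\cM\cap\{r\le1\}$. On a fixed ball $B$ containing the sonic sphere, the profile $W_\eps=(h_\eps,U_\eps)|_{t=-1/b}$ satisfies $\|W_\eps-\bar W\|_{H^{N-1}(B)}\le C\eps$. It is the only self-similar profile in an $\eps$-independent neighborhood of $\bar W$ in $H^N(B)$.
\end{theorem}

\subsubsection{Discussion}
The closest earlier results are \cite{GHJ2} and \cite{GHJS}. The first constructs, for small $\eps$, asymptotically flat solutions with a naked singularity that are exactly self-similar near it. It does not treat perturbations of the collapsing core. The second proves nonlinear radial stability of the Newtonian flow. We know of no earlier proof that naked singularities form from an open set of data for a fluid with pressure. For dust this goes back to Christodoulou \cite{Ch1}, whereas his scalar field examples \cite{Ch2} are unstable in a class of rough data \cite{Ch3}. For recent work on the stability and instability of implosions without gravity, see \cite{Ci,CRS}. We do not use \cite{GHJ2}. The profile $W_\eps$, which is the branch singled out in \cite{OP} by its Newtonian limit, is obtained here as a limit of the evolution.

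The strategy comes from the study of radiative shocks by Nguyen, Plaza and Zumbrun \cite{NPZ}. They solve for the elliptic unknown of a hyperbolic--elliptic system, which leaves a nonlocal term of order zero. They analyze the eigenvalue equation at the point where a characteristic speed vanishes, separating a power-like mode from the regular ones. They then close the nonlinear argument using linear bounds that lose derivatives, and recover those derivatives from a damping estimate. Here the constraint \eqref{constraint} is the elliptic equation and the sonic sphere is the degenerate point. The damping comes from the expansion of the flow in similarity variables, a mechanism used for implosions in \cite{MRRS,GHJS}.

Our main observation is that this scheme tolerates a small top-order change of the \emph{equation} as readily as a quadratic error. In the gauge \eqref{metric}, relativity is such a change. No relativistic spectral problem has to be solved, and the pressure law need not admit a self-similar solution at all. Selecting the collapse time by a topological argument is standard; see \cite{Do,GHJS}. That the singularity is visible because light is much faster than the fluid is the picture of \cite{OP}.

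The results are confined to spherical symmetry and to small $\eps$, and $\zeta_0$ is not explicit. Numerical work indicates that the Larson--Penston flow has a nonspherical instability \cite{HaM}. The theorems say nothing about cosmic censorship in vacuum.

\subsection{Abstract framework}\label{sec:frame}
Given $\tau_0\in\R$, we introduce similarity variables by
\begin{equation}\label{simvar}
t=\int_{\tau_0}^\tau\frac{e^{-s}\,ds}{\alpha(2s)},\qquad z=e^\tau x,\qquad y=|z|,\qquad H=h-2\tau,
\end{equation}
and we let $T<\infty$ be the value of $t$ at $\tau=\infty$. The constraint is solved by $m/r=y^2\cK e^H$, where
\[
\cK f(z)=\int_0^1f(sz)\,s^2\,ds .
\]
With $a=\alpha(H+2\tau)/\alpha(2\tau)$, and with $n,c_1,c_2$ evaluated at $H+2\tau$, the pair $W=(H,U)$ satisfies
\begin{equation}\label{sim}
\begin{aligned}
H_\tau+z\cdot\nabla H+2+a\big(U\cdot\nabla H+c_1\Div U\big)&=0,\\
U_\tau+z\cdot\nabla U+a\big(U\cdot\nabla U+\Gamma^2c_2\nabla H+(\cK e^H+\eps ne^H)z\big)&=0,
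\end{aligned}
\end{equation}
where $\Gamma^2=1+\eps(|U|^2-2y^2\cK e^H)$. We abbreviate this to
\[
W_\tau+A_j[W]\,\partial_jW+G[W]=0 .
\]
The matrix $S=\operatorname{diag}(\Gamma^2c_2,\,c_1I_3)$ symmetrizes the $A_j$. The system is autonomous if $n\equiv1$, and $\bar W$ is a stationary solution if $\zeta=0$.

We pose \eqref{sim} on $B=\{y<Y\}$. The radius $Y\ge8$ is chosen in Section \ref{sec:ext} and depends only on $\bar W$. Let $X^k$ be the space of radial pairs in $H^k(B)$, with norm $\|\cdot\|_k$. By Minkowski's inequality, $\|\nabla^k\cK f\|_0\le\|\nabla^kf\|_0$ for all $k\ge0$, and $\cK$ is also bounded on $L^\infty$. We split off the Newtonian coefficients:
\begin{equation}\label{split}
A_j=(z_j+U_j)I+\begin{pmatrix}0&e_j^\top\\e_j&0\end{pmatrix}+\tilde A_j,\qquad
G=\begin{pmatrix}2\\ z\,\cK e^H\end{pmatrix}+\tilde G .
\end{equation}
Let $3\le k\le N$. Since $H^k(B)$ is an algebra, the maps $\tilde A_j$, $\tilde G$ and $S-I$, from $\{\|W-\bar W\|_k\le1\}$ to $H^k(B)$, are bounded by $C\zeta$ and have Lipschitz constant at most $C\zeta$, uniformly in $\tau$.

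On $\partial B$, for $W=\bar W$ and $\zeta=0$, the matrix $SA_jz_j/Y$ has eigenvalues $v(Y)$ and $v(Y)\pm1$. These exceed $1$ by \eqref{H1}. So the boundary is strictly outflowing when $\zeta$ and $\|W-\bar W\|_3$ are small, and no boundary condition is imposed. Linear problems are solved by extending the coefficients and data to $\R^3$ and restricting the solution. The bounds on $\cK$ then allow the usual iteration for symmetric hyperbolic systems \cite{Ka}. It gives a unique local solution in $C(X^N)\cap C^1(X^{N-1})$, which depends continuously on the data and the initial time, is smooth if the data are, and continues as long as $\|W-\bar W\|_N$ stays small.

Let $\bar A_j$ be the value of $A_j$ at $W=\bar W$, $\zeta=0$. The only operator we linearize is the Newtonian one,
\[
\cL Z=-\bar A_j\partial_jZ-\cB Z,\qquad
\cB Z=\begin{pmatrix}Z_U\cdot\nabla\bar H\\ Z_U\cdot\nabla\bar U+z\,\cK(\bar\rho Z_H)\end{pmatrix},\qquad Z=(Z_H,Z_U).
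\]
As $\cB$ is bounded, $\cL$ generates a $C^0$ semigroup on each $X^k$.

\section{The Newtonian eigenvalue problem}\label{sec:spec}

\subsection{Expansion and asymptotic behavior}
We need two properties of the profile. Monotonicity of this kind is also central to \cite{GHJS}. A short derivation from \eqref{H1}--\eqref{H2} is given in Appendix \ref{app:profile}.

\begin{lemma}\label{lem:profile}
We have $v'\ge\omega\ge\frac13$ on $[0,\infty)$. Moreover, for some constant $K_0$,
\begin{equation}\label{K0}
|\bar H+2\log y|+|\bar u|+vq/y+y|\bar H'|+y|\bar u'|\le K_0\qquad(y\ge1),
\end{equation}
and $(y\partial_y)^j(\bar H,\bar u)$ is bounded for each $j\ge1$.
\end{lemma}

\subsection{Reduction to a scalar equation}
Let $Z$ be a radial $C^2$ solution of $Z_\tau=\cL Z$. Identify $Z_U$ with its radial component and put $\psi=\int_0^yqZ_H$. We multiply the first equation by $q$, use $(vq)'=q$, and integrate from $0$. The two equations become
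\[
(\partial_\tau-1)\psi+v\psi'+qZ_U=0,\qquad
(\partial_\tau-1)Z_U+(vZ_U)'+(\psi'/q)'+\psi/y^2=0 .
\]
Eliminating $Z_U$, we find
\begin{equation}\label{wave}
\cP_0\psi-(\partial_\tau-1)\cP_1\psi-(\partial_\tau-1)^2\psi/q=0 .
\end{equation}
An eigenfunction of $\cL$ with eigenvalue $\sigma$ therefore gives a solution $\psi=\cO(y^3)$ of \eqref{mode}, and it is determined by $\psi$. Differentiating the Larson--Penston flow in $t$ gives
\begin{equation}\label{Phi}
\cL\Phi=\Phi,\qquad \Phi=(2+z\cdot\nabla\bar H,\ z\cdot\nabla\bar U),
\end{equation}
and the corresponding function $\psi$ is $\psi_1=(y-v)q$.

\subsection{Solutions near $y_*$}
The leading coefficient of \eqref{mode} has a simple zero at $y_*$. With $\kappa=v'(y_*)>\frac12$, the Frobenius exponents there are
\begin{equation}\label{exponents}
0\qquad\text{and}\qquad(1-\sigma)/\kappa .
\end{equation}
The origin is also a regular singular point, with exponents $0$ and $3$. There are no other singular points on $[0,\infty)$.

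\begin{lemma}\label{lem:spec}
Let $k\ge4$. The only eigenvalue of $\cL$ on the complexification of $X^k$ with $\Real\sigma\ge0$ is $\sigma=1$, and it is algebraically simple.
\end{lemma}

\begin{proof}
Let $Z$ be an eigenfunction with $\Real\sigma\ge0$. Then $Z\in C^2$ and $\psi\in C^3$. Near $0$, $\psi$ is a multiple of the Frobenius solution with exponent $3$, so it is analytic.

Both exponents \eqref{exponents} have real part less than $2$. So a solution on either side of $y_*$ that contains a power or logarithmic singularity is not $C^2$ up to $y_*$. Hence on each side $\psi$ is the restriction of a solution analytic at $y_*$. The difference of these two analytic solutions vanishes to order at least $2$. No such order is an exponent, so the difference is zero. Thus $\psi$ is analytic at $y_*$, and it continues analytically to $[0,\infty)$. Condition \eqref{D} gives $\sigma=1$. The eigenspace is spanned by $\Phi$, because $\psi$ is determined by its germ at $0$.

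Suppose that $(\cL-1)Z=\Phi$, and let $\psi_2=\int_0^yqZ_H$. Applying \eqref{wave} to $e^\tau(Z+\tau\Phi)$ gives $\cP_0\psi_1=0$ and $\cP_0\psi_2=\cP_1\psi_1$. We multiply the second identity by $\psi_1$ and integrate by parts on $(0,y_*)$. The boundary terms from $\cP_0$ vanish, since $\psi_i=\cO(y^3)$ and $v(y_*)=1$. Therefore
\[
0=\int_0^{y_*}\psi_1\cP_1\psi_1\,dy=\frac{v\psi_1^2}q(y_*)=(y_*-1)^2q(y_*),
\]
which is false.
\end{proof}

\section{Nonlinear damping and linear decay}\label{sec:damp}

\begin{proposition}\label{prop:damp}
There exist $k_0\ge4$ and $\eta_0,C>0$ such that the following holds with $N:=k_0+2$. Let $W$ solve \eqref{sim} with $\zeta+\|W-\bar W\|_N\le\eta\le\eta_0$. Let $k_0\le k\le N$, and let $Z\in C(X^{k+1})\cap C^1(X^k)$ solve
\begin{equation}\label{lin}
Z_\tau+A_j[W]\,\partial_jZ+\cB Z=f .
\end{equation}
Then $\cE_k=\int_B(S\nabla^kZ\cdot\nabla^kZ+SZ\cdot Z)$ is equivalent to $\|Z\|_k^2$, and
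\begin{equation}\label{damp}
\frac d{d\tau}\cE_k\le-4\cE_k+C\big(\|Z\|_0^2+\|f\|_k^2\big).
\end{equation}
\end{proposition}

\begin{proof}
Here $\nabla^kZ$ is the array of all ordered derivatives $\partial_{i_1}\cdots\partial_{i_k}Z$. We write $C_0$ for constants that depend only on $\bar W$ and $Y$, and $C$ for constants that may also depend on $N$. By \eqref{split} and the equation for $W$,
\[
\|A_j-\bar A_j\|_N+\|S-I\|_{W^{1,\infty}}+\|S_\tau\|_{L^\infty}\le C\eta .
\]
Apply $\nabla^k$ to \eqref{lin} and pair with $S\nabla^kZ$. As the boundary is outflowing, integration by parts gives
\[
-\int_BSA_j\partial_j\nabla^kZ\cdot\nabla^kZ\le(C_0+C\eta)\|\nabla^kZ\|_0^2 .
\]
The only nonconstant part of $\bar A_j$ is $\omega z_jI$. The matrix $\partial_i(\omega z_j)$ is symmetric, with eigenvalues $\omega,\omega,v'$, and these are at least $\frac13$ by Lemma \ref{lem:profile}. The top-order part of $[\nabla^k,\bar A_j]\partial_jZ$ is a sum of $k$ terms, in each of which this matrix acts on one index of $\nabla^kZ$. Hence
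\[
-\int_B[\nabla^k,\bar A_j]\partial_jZ\cdot S\nabla^kZ\le\Big(-\frac k3+C\eta\Big)\|\nabla^kZ\|_0^2+C\|Z\|_{k-1}\|Z\|_k .
\]
By the standard commutator estimate and the bound on $\cK$,
\[
\|[\nabla^k,A_j-\bar A_j]\partial_jZ\|_0\le C\eta\|Z\|_k,\qquad
\|\nabla^k\cB Z\|_0\le C_0\|\nabla^kZ\|_0+C\|Z\|_{k-1}.
\]
The same computation without derivatives gives
\begin{equation}\label{L2}
\frac d{d\tau}\int_BSZ\cdot Z\le C\big(\|Z\|_0^2+\|f\|_0^2\big).
\end{equation}
Altogether,
\[
\frac12\frac d{d\tau}\cE_k\le\Big(C_0-\frac k3\Big)\|\nabla^kZ\|_0^2+C\eta\|Z\|_k^2
+C\big(\|Z\|_{k-1}+\|f\|_k\big)\|Z\|_k+C\|f\|_0^2 .
\]
Choose $k_0\ge3(C_0+4)$, which fixes $N$, and then take $\eta_0$ small. Young's inequality and the interpolation inequality $\|Z\|_{k-1}\le\gamma\|\nabla^kZ\|_0+C_\gamma\|Z\|_0$, with $\gamma$ small, give \eqref{damp}.
\end{proof}

\begin{corollary}\label{cor:lin}
There are $\nu\in(0,\frac12)$ and a bounded projection $\Pi$ of $X^{k_0}$ onto $\R\Phi$, commuting with the semigroup, such that
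\begin{equation}\label{decay}
\|e^{\tau\cL}(I-\Pi)Z\|_{k_0}\le Ce^{-2\nu\tau}\|Z\|_{k_0}\qquad(\tau\ge0).
\end{equation}
\end{corollary}

\begin{proof}
Take $W=\bar W$, $\zeta=0$ and $f=0$ in \eqref{damp} and \eqref{L2}. For smooth $Z$, and then by density for all $Z$,
\[
\|e^{\tau\cL}Z\|_{k_0}\le Ce^{-2\tau}\|Z\|_{k_0}+Ce^{C\tau}\|Z\|_0 .
\]
The embedding $X^{k_0}\subset X^0$ is compact. So the image of the unit ball under $e^{\tau\cL}$ is covered by finitely many balls of radius $3Ce^{-2\tau}$. By Nussbaum's formula \cite{Nu}, the essential growth bound of the semigroup is at most $-2$. Consequently \cite[Section V.3]{EN}, the spectrum of $\cL$ in $\Real\sigma\ge-1$ consists of finitely many eigenvalues of finite multiplicity, and the semigroup is $\cO(e^{-\tau})$ on the complementary spectral subspace. Lemma \ref{lem:spec} completes the proof.
\end{proof}

We shall use these estimates in two situations.

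\begin{corollary}\label{cor:two}
Let $\eta$ be sufficiently small, and let $W$ and $W'$ be solutions of \eqref{sim} as in Proposition \ref{prop:damp}, on a time interval starting at $\tau_1$.

\textup{(a)} The difference $Z=W-\bar W$ satisfies $Z_\tau=\cL Z+Q$, where $\|Q\|_{k_0}\le C(\zeta+\|Z\|_{N-1}^2)$. Moreover,
\begin{equation}\label{dampint}
\|Z(\tau)\|_k^2\le Ce^{-2(\tau-\tau_1)}\|Z(\tau_1)\|_k^2+C\int_{\tau_1}^\tau e^{-2(\tau-s)}\big(\|Z(s)\|_0^2+\zeta^2\big)\,ds
\end{equation}
for $k=N-1$, and also for $k=N$ if $W$ is smooth.

\textup{(b)} The difference $Z=W-W'$ satisfies $Z_\tau=\cL Z+Q$, where $\|Q\|_{k_0}\le C\eta\|Z\|_{N-1}$. It obeys \eqref{dampint} for $k=N-1$, without the term $\zeta^2$.
\end{corollary}

\begin{proof}
In case (a), $Z$ solves \eqref{lin} with
\[
f=-\tilde A_j\partial_j\bar W-\tilde G-\big(0,\ z\,\cK(\bar\rho(e^{Z_H}-1-Z_H))\big).
\]
Thus $\|f\|_k\le C(\zeta+\|Z\|_k^2)$ for $k_0\le k\le N$. In case (b) it solves \eqref{lin} with
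\begin{align*}
f={}&-Z_U\cdot\nabla(W'-\bar W)-\big(0,\ z\,\cK(e^H-e^{H'}-\bar\rho Z_H)\big)\\
&-(\tilde A_j[W]-\tilde A_j[W'])\partial_jW'-(\tilde G[W]-\tilde G[W']),
\end{align*}
where $H'$ is the first component of $W'$. Thus $\|f\|_k\le C\eta\|Z\|_k$ for $k_0\le k\le N-1$. In both cases $Q=f-(A_j[W]-\bar A_j)\partial_jZ$, which gives the bounds on $Q$. The term $C\eta^2\|Z\|_k^2$ in \eqref{damp} is at most $2\cE_k$, and Gronwall's inequality gives \eqref{dampint}.
\end{proof}

\section{Nonlinear analysis}\label{sec:nonlin}

The parameter $\tau_0$ in \eqref{simvar} amounts to a choice of the collapse time. Given physical data $(h_0,U_0)$, the data for \eqref{sim} are
\begin{equation}\label{data}
W(\tau_0,z)=\big(h_0(e^{-\tau_0}z)-2\tau_0,\ U_0(e^{-\tau_0}z)\big).
\end{equation}

\begin{proposition}\label{prop:trap}
There is $C_1$ such that the following holds for all sufficiently small $\delta>0$. Let $\zeta\le\delta^2$, and let $(h_0,U_0)$ be smooth radial data within $\delta^2$ of $\bar W$ in $H^N(\{r<2Y\})$. Then, for some $\tau_0\in[-2\delta,2\delta]$, the solution of \eqref{sim}, \eqref{data} exists for all $\tau\ge\tau_0$ and satisfies
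\begin{equation}\label{trapped}
\|W(\tau)-\bar W\|_N\le C_1\delta .
\end{equation}
\end{proposition}

\begin{proof}
Put $Z=W-\bar W$ and $\Pi Z=\beta\Phi$. By \eqref{Phi} and Taylor's formula,
\[
Z(\tau_0)=-\tau_0\Phi+\cO(\delta^2)\ \text{ in }X^N,\qquad \beta(\tau_0)=-\tau_0+\cO(\delta^2).
\]
Let $\Theta(\tau)=\sup_{[\tau_0,\tau]}\|Z\|_N$. As long as $|\beta|\le3\delta$ and $\Theta$ is small, Duhamel's formula for $(I-\Pi)Z$, \eqref{decay} and Corollary \ref{cor:two}(a) give $\|Z\|_{k_0}\le C(\delta+\Theta^2)$. Inserting this in \eqref{dampint} with $k=N$, we get
\[
\Theta\le C(\delta+\Theta^2).
\]
By continuity, the solution exists and satisfies \eqref{trapped} for as long as $|\beta|\le3\delta$. During that time
\[
\frac{d\beta}{d\tau}=\beta+\cO(\delta^2),
\]
so $|\beta|$ is strictly increasing whenever $\delta\le|\beta|\le3\delta$.

Let $I_\pm$ be the set of $\tau_0\in[-2\delta,2\delta]$ for which there is $\tau_1\ge\tau_0$ with $|\beta|<3\delta$ on $[\tau_0,\tau_1]$ and $\pm\beta(\tau_1)>\delta$. These sets are relatively open, by continuous dependence. They are disjoint, by the monotonicity just noted. Also $\mp2\delta\in I_\pm$. Since an interval is connected, some $\tau_0$ lies in neither set. For this $\tau_0$ we have $|\beta|\le\delta$ at all times.
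\end{proof}

\begin{proposition}\label{prop:conv}
Let $n\equiv1$ and $\eps\le\delta^2$, with $\delta$ sufficiently small. Then \eqref{sim} has exactly one stationary solution $W_\eps$ satisfying \eqref{trapped}, and $\|W_\eps-\bar W\|_{N-1}\le C\eps$. Every solution given by Proposition \ref{prop:trap} obeys
\begin{equation}\label{conv}
\|W(\tau)-W_\eps\|_{N-1}\le C\delta e^{-\nu\tau}.
\end{equation}
\end{proposition}

\begin{proof}
Let $Z$ be the difference of two solutions that satisfy \eqref{trapped} for all $\tau\ge\tau_1$. Since $Z$ is bounded, we may integrate its unstable component from infinity:
\begin{align*}
Z(\tau)={}&e^{(\tau-\tau_1)\cL}(I-\Pi)Z(\tau_1)+\int_{\tau_1}^\tau e^{(\tau-s)\cL}(I-\Pi)Q(s)\,ds\\
&-\int_\tau^\infty e^{\tau-s}\,\Pi Q(s)\,ds .
\end{align*}
For $j\ge1$ put $w_j(\tau)=\min(e^{\nu(\tau-\tau_1)},j)$ and $\Theta_j=\sup_{\tau\ge\tau_1}w_j\|Z\|_{N-1}$. Then $\Theta_j$ is finite, and $w_j(\tau)\le e^{\nu|\tau-s|}w_j(s)$. By \eqref{decay} and Corollary \ref{cor:two}(b), with $\eta=\cO(\delta)$,
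\[
w_j\|Z\|_0\le C\big(\|Z(\tau_1)\|_{N-1}+\delta\Theta_j\big).
\]
By \eqref{dampint} without $\zeta^2$, the same bound holds for $\Theta_j$. We absorb $C\delta\Theta_j$ and let $j\to\infty$ to obtain
\begin{equation}\label{contract}
\|Z(\tau)\|_{N-1}\le Ce^{-\nu(\tau-\tau_1)}\|Z(\tau_1)\|_{N-1}.
\end{equation}

Let $W$ be given by Proposition \ref{prop:trap}. The equation is autonomous, so \eqref{contract} applies to $W(\cdot+s)-W$, uniformly for $0\le s\le1$. Summing over unit intervals shows that $W(\tau)$ converges in $X^{N-1}$, at the rate \eqref{conv}, to a limit $W_\eps$. The limit is stationary, and it satisfies \eqref{trapped} by weak compactness. By \eqref{contract}, two such stationary solutions coincide.

Finally, let $Z=W_\eps-\bar W$, so that $\cL Z=-Q$. Since $0$ is not in the spectrum of $\cL$, Corollary \ref{cor:two}(a) gives $\|Z\|_0\le C(\eps+\delta\|Z\|_{N-1})$. Letting $\tau\to\infty$ in \eqref{dampint} gives $\|Z\|_{N-1}\le C(\|Z\|_0+\eps)$. Hence $\|Z\|_{N-1}\le C\eps$.
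\end{proof}

\section{The exterior region and the causal structure}\label{sec:ext}

So far the solution is known only on the shrinking core
\[
\cC=\{0\le t<T,\ r\le Ye^{-\tau}\}.
\]
We extend it with the scale-invariant local existence result of Appendix \ref{app:local}. At radius $r$, that result gives a lifespan comparable to the time sound needs to travel a distance $r$. Near the edge of the core this exceeds the time left until collapse, provided $Y$ is large. It also exceeds the time light needs to travel the same distance, provided $\eps$ is small.

\subsection{Choice of the data and the constants}
For $R\ge Y$, define
\begin{gather*}
h_*=\bar H(r)-\log(1+r^2/R^2),\qquad U_*=\frac{\bar U(x)}{1+r^2/R^2},\\
h_\flat(r)=-2\log r-\log(1+r^2/R^2).
\end{gather*}
Put $\ell_0=Ye^{-\tau_0}/2$, so that $\ell_0\ge2$. For each $\ell>0$ we shall apply Lemma \ref{lem:local} on the interval $|r-\ell|\le\ell/2$, as follows.
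\begin{itemize}
\item If $\ell>\ell_0$, take $t_1=0$, $h_1=h_\flat(\ell)$, and the initial data.
\item If $\ell=Ye^{-\tau}/2\le\ell_0$, take $t_1=t(\tau)$, $h_1=-2\log\ell$, and the values of the core solution. The interval then corresponds to $Y/4\le y\le3Y/4$, and $h-h_1=H+2\log(Y/2)$.
\end{itemize}
By \eqref{K0}, the hypothesis \eqref{Kbound} of the lemma holds in both cases with a constant $K$ that depends only on $K_0$. For this we need only $\zeta_0\le1$ and, in the second case, \eqref{trapped} with $\delta$ small in terms of $Y$.

We now fix the constants, in this order. Let $\lambda=\lambda(K)\in(0,1)$ be given by Lemma \ref{lem:local}, and set $Y=8/\lambda$. This determines $N$. Next fix $\delta$, as small as required above and in Section \ref{sec:nonlin}. Then fix $R$ so large that $(h_*,U_*)$ is within $\delta^2/2$ of $\bar W$ in $H^N(\{r<2Y\})$. Finally take $\zeta_0$ small in terms of all these constants. In particular, Proposition \ref{prop:trap} applies to all data in Theorem \ref{thm:main}. The constants below may depend on $Y$ and $R$, but not on $\eps$, $n$ or the data.

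\subsection{Continuation beyond the collapse time}
Define $\theta(r)=r/\alpha(h_\flat(r))$. Since $|(\log\alpha)'|\le2\eps$, a bounded change of $h$ changes $\alpha$ by a factor $1+\cO(\eps)$. Also
\begin{equation}\label{theta}
\theta(0+)=0,\qquad \theta'(r)=\frac{1+\cO(\eps)}{\alpha(h_\flat(r))}>0 .
\end{equation}

\begin{proposition}\label{prop:ext}
The core solution extends to a smooth solution, with data $(h_0,U_0)$, on
\[
\cM=\{0\le t<T+\tfrac12\lambda\,\theta(r)\}.
\]
On $\cM$ we have $|u|+|m|/r\le C$. At points of $\cM$ where $t\ge T$ or $r\ge\ell_0$, we also have
\begin{equation}\label{hflat}
|h-h_\flat(r)|\le C .
\end{equation}
\end{proposition}

\begin{proof}
Lemma \ref{lem:local} gives a smooth solution on a trapezoid $\cT_\ell$ for each $\ell>0$. We first check that these solutions are compatible. The side of $\cC$ is strictly outflowing for \eqref{sys}: for the acoustic speeds this was seen in Section \ref{sec:frame}, and for the speed $0$ it holds because $\cC$ shrinks. By Lemma \ref{lem:unique}, the solution on each $\cT_\ell$ agrees with the core solution on $\cT_\ell\cap\cC$. Now take two trapezoids. If both start at $t=0$, they have the same data on their overlap. Otherwise the later base lies in $\cC$, where both solutions agree with the core solution. In either case Lemma \ref{lem:unique} shows that they agree on their whole intersection.

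By \eqref{simvar},
\[
T-t(\tau)=(1+\cO(\eps))\,\frac{e^{-\tau}}{\alpha(2\tau)} .
\]
Thus $T-t_1=(1+\cO(\eps))\,2\theta(\ell)/Y$ when $\ell\le\ell_0$. Since $\theta$ is increasing and $Y=8/\lambda$, we get
\[
T-t_1\le(1+\cO(\eps))\,\lambda\theta(\ell)/4\qquad\text{for all }\ell>0 .
\]
The trapezoid $\cT_\ell$ contains the vertical segment over $r=\ell$ that starts at $t_1$ and has length $\lambda\ell/\alpha(h_1)=(1+\cO(\eps))\lambda\theta(\ell)$. This segment therefore extends beyond $T+\lambda\theta(\ell)/2$. If $t_1>0$, the points $(t,\ell)$ with $0\le t\le t_1$ lie in the relative interior of $\cC$. So the relative interiors of $\cC$ and of the trapezoids cover $\cM$. The bounds follow from \eqref{trapped} in $\cC$, and from Lemma \ref{lem:local} on the vertical segments.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) By Proposition \ref{prop:ext}, $2\eps m/r\le C\eps$ and $\Gamma=1+\cO(\eps)$. In particular the initial slice is complete. It is asymptotically flat by Remark \ref{rem:data} and Lemma \ref{lem:profile}.

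(ii) Along the center, the element of proper time is $\eps^{-1/2}\alpha\,dt=\eps^{-1/2}ae^{-\tau}d\tau$, and $a$ is bounded. Moreover $\rho=e^{H+2\tau}\to\infty$. Now use \eqref{scal}.

(iii) The outgoing radial null curves of \eqref{metric} solve
\begin{equation}\label{ray}
\frac{dt}{dr}=\frac{\sqrt\eps}{\alpha(\Gamma+\sqrt\eps\,u)} .
\end{equation}
The right side is positive on $\cM$. By \eqref{theta} and \eqref{hflat}, it is at most $2\sqrt\eps\,\theta'(r)$ wherever $t\ge T$. Let $t(r;t_c)$ be the solution that leaves the center at time $t_c\in[0,T)$. Then
\[
t_c\le t(r;t_c)\le T+2\sqrt\eps\,\theta(r).
\]
As $2\sqrt\eps<\lambda/2$, this curve stays in $\cM$ and is defined for all $r$. It is strictly increasing in $t_c$. The limit $t_\cN(r)=\lim_{t_c\uparrow T}t(r;t_c)$ solves \eqref{ray} for $r>0$ and satisfies $T\le t_\cN\le T+2\sqrt\eps\,\theta$. Hence $t_\cN(0+)=T$. The curvature bounds follow from \eqref{scal} and \eqref{hflat}.

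(iv) The function $t$ has timelike gradient. Every point of $\cM_0$ lies in a set $\{t\le t(r;t_c)\}$ with $t_c<T$. A past-directed causal curve cannot leave this set, since its boundary is a future light cone. Along such a curve $r$ stays bounded, because for large $r$ we have $|dr/dt|\le C\eps^{-1/2}\alpha\le C\eps^{-1/2}r$. So the curve remains in a compact subset of $\cM_0$, and if it is inextendible it reaches $t=0$. Hence the initial slice $\Sigma$ is a Cauchy surface for $\cM_0$.

We next bound the affine lengths. Consider the region
\[
\cW=\{r\ge\ell_0,\ t(r;0)\le t\le t_\cN(r)\}
\]
between $\cN_0$ and $\cN$. For a point of $\cW$, let $w$ be the time at which the outgoing ray through it crosses $r=\ell_0$. Then $w$ is a smooth optical function with values in a compact interval, and $L=-\nabla w$ is an outgoing geodesic null field. With the unit vector $\be=\Gamma\partial_r$, write
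\[
L=\chi(\bu+\be),\qquad \underline L=(2\chi)^{-1}(\bu-\be),\qquad\chi>0 .
\]
Then $g(L,\underline L)=-1$ and $\underline Lw=1$, while
\[
Lr=\chi(\Gamma+\sqrt\eps\,u),\qquad \underline Lr=-(2\chi)^{-1}(\Gamma-\sqrt\eps\,u).
\]
Along any radial null geodesic with affine parameter $s$ and tangent $\dot\gamma$, the Raychaudhuri equation reads
\begin{equation}\label{Ray}
\frac{d^2r}{ds^2}=-\frac r2\Ric(\dot\gamma,\dot\gamma)=-4\pi r(\varrho+P)\,g(\dot\gamma,\bu)^2\le0 .
\end{equation}
Applied to $L$, together with \eqref{hflat}, it gives
\[
\frac d{dr}\log(Lr)=-\frac{4\pi r(\varrho+P)}{(\Gamma+\sqrt\eps\,u)^2}=\cO(r^{-3})
\]
along the outgoing rays in $\cW$. The function $Lr$ is positive and continuous on the compact set $\cW\cap\{r=\ell_0\}$. Hence $Lr$, $\chi$ and $-\underline Lr$ all lie between $1/C_2$ and $C_2$ throughout $\cW$, for some constant $C_2$ depending on the solution.

Let $\gamma$ be the geodesic that leaves $\cN_0$ at a large radius with tangent $\underline L$. Along it $|dr/dw|\le C_2$. So it stays in $\cW$ until it meets $\cN$, and by then $r$ has decreased by an amount bounded independently of the starting point. By \eqref{Ray}, $dr/ds\le-1/C_2$ along $\gamma$. Therefore the affine length of $\gamma$ in $\cM_0$ is bounded independently of the starting point.

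It remains to show that $\gamma$ is no longer in any larger globally hyperbolic development. Suppose that $\gamma\cap\cM_0$ had a future endpoint $p$ in such a development. The geodesic meets every cone $t=t(r;t_c)$ with $0\le t_c<T$. So the compact set $J^-(p)\cap J^+(\Sigma)$ contains the whole line $\{r=0,\ 0\le t<T\}$. By (ii), $\Scal$ is unbounded on that line, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
For $n\equiv1$ we have $\alpha(2\tau)=e^{-(1-b)\tau}$, so $T-t=e^{-b\tau}/b$ and $\theta(r)\le r^b$. The stationary solution $W_\eps$ defines a self-similar solution on the core for all $\tau\in\R$. Extend it as in Proposition \ref{prop:ext}, using for every $\ell>0$ the trapezoid based in the core. This family of trapezoids is scale invariant. By uniqueness, the extension is a self-similar solution on $\{t-T<\lambda r^b/2\}$. We denote it by $(h_\eps,u_\eps)(t-T,r)$. It depends only on $\eps$.

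In $\cC$, the asserted estimate follows from \eqref{conv} and the Sobolev inequality. Any other point of $\cM$ with $r\le1$ lies in $\cT_\ell$ with $\ell=r=Ye^{-\tau}/2$. On the base of this trapezoid, the values of $(h,u,m/r)$ for the two solutions differ by at most $Ce^{-\nu\tau}\le Cr^\nu$. The last assertion of Lemma \ref{lem:local} propagates this bound to all of $\cT_\ell$. The statements about $W_\eps$ are contained in Proposition \ref{prop:conv}.
\end{proof}

\appendix

\section{Properties of the Larson--Penston profile}\label{app:profile}

\begin{proof}[Proof of Lemma \ref{lem:profile}]
Put $\mu=vq/y=yv\bar\rho$ and $J=-v\bar H'$. From \eqref{LP} and $(vq)'=q$,
\begin{gather}
(1-v^2)\bar u'=\omega(\mu-2),\qquad \frac{y\mu'}\mu=\frac{1-\omega}\omega,\label{A1}\\
(1-v^2)J=v^2(\bar\rho-2\omega),\qquad y\omega'=1-3\omega+J .\label{A2}
\end{gather}
By \eqref{A1} and \eqref{H1}, $\mu$ is strictly increasing and $\mu(y_*)=2$. Also $v<1$ for $y<y_*$ and $v>1$ for $y>y_*$. Hence $(2-\mu)/(1-v^2)>0$ for $y\ne y_*$.

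At a critical point $y\ne0,y_*$ of $\omega$ we have $v'=\omega$ and $J=3\omega-1$. Differentiating \eqref{A2} there, and using $\bar\rho'=-\bar\rho J/v$, we find
\[
y^2\omega''=yJ'=(3\omega-1)\,\frac{2-\mu}{1-v^2}.
\]
The point $y_*$ is not critical, since $y_*\omega'(y_*)=1-2/y_*>0$ by \eqref{H2}. So $\omega$ has no local maximum with value greater than $\frac13$. By \eqref{H1}, $\omega$ is therefore nondecreasing, and $v'=\omega+y\omega'\ge\omega$.

For $y\ge y_*$ we now have $y\mu'/\mu\le y_*-1<2$, so $\mu=o(y^2)$. For $y\ge6$ we have $v\ge2$, and \eqref{A1} gives $|\bar u'|\le4\mu/y^2$. Hence $\bar u'\to0$ and $\omega\to1$. Then $\mu=\cO(y^{1/2})$, so $\bar u$ is bounded. Then $1-\omega=\cO(1/y)$, so $\mu$ is bounded. It follows that $y^2\bar\rho=\mu/\omega$ is bounded above and below for $y\ge1$, that $\bar u'=\cO(y^{-2})$, and that $\bar H'=-(\bar u'+2\omega)/v=\cO(1/y)$. This is \eqref{K0}. Finally, for $y\ge6$, \eqref{A1} expresses $y\bar u'$ and $y\mu'$ as smooth functions of $(\bar u,\mu,1/y)$. This gives the higher bounds by induction.
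\end{proof}

\section{A scale-invariant local existence lemma}\label{app:local}

Away from the center, \eqref{sys} is a local system for $(h,u,m)$ in one space variable. Its principal part is block diagonal, with speeds $\alpha(u\pm\Gamma\sqrt{c_1c_2})$ and $0$, and it has a smooth basis of eigenvectors. We call a side of a region \emph{strictly outflowing} if all three families of characteristics leave the region transversally through it.

\begin{lemma}\label{lem:local}
For every $K$ there are $\lambda\in(0,1)$ and $K_1,\zeta_1>0$ with the following property. Suppose that $\eps+\|n-1\|_{C^3}\le\zeta_1$, $\ell>0$ and $\ell^2e^{h_1}\le1$. At time $t_1$, let $C^1$ data be given on $|r-\ell|\le\ell/2$, with $m_r=r^2\rho$ and
\begin{equation}\label{Kbound}
|h-h_1|+|u|+|m|/r+r|h_r|+r|u_r|\le K .
\end{equation}
Then \eqref{sys} has a $C^1$ solution on the trapezoid
\[
\cT=\Big\{0\le s\le\lambda,\ \Big|\frac r\ell-1\Big|\le\frac12-\frac s{4\lambda}\Big\},\qquad s=\frac{\alpha(h_1)(t-t_1)}\ell,
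\]
and the sides of $\cT$ are strictly outflowing. The solution satisfies $m_r=r^2\rho$, satisfies \eqref{Kbound} with $K_1$ in place of $K$, and is smooth if the data are. For two such solutions, the supremum over $\cT$ of the difference of $(h,u,m/r)$ is at most $K_1$ times its supremum at $t_1$.
\end{lemma}

\begin{proof}
Use $s$ and $r/\ell\in[\frac12,\frac32]$ as independent variables and $(h-h_1,u,m/\ell)$ as unknowns. The parameters $\ell$ and $h_1$ then enter only through $\alpha(h)/\alpha(h_1)$, $n(h)$, $n'(h)$ and $\ell^2\rho=\ell^2e^{h_1}e^{h-h_1}$. On any fixed bounded set of values of the unknowns, and for $\zeta_1$ small, the quantities $\alpha(h)/\alpha(h_1)$, $\Gamma$, $c_1$ and $c_2$ lie in $[\frac12,2]$. The coefficients, the matrix of eigenvectors and its inverse are bounded in $C^2$ there, uniformly in $\ell$ and $h_1$. The data are bounded in $C^1$ in terms of $K$.

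The classical $C^1$ theory \cite[Chapter 1]{LY} now gives a solution on the domain of determinacy for $s\le\lambda_0(K)$, with $C^1$ norm and speeds bounded by some $K_2(K)\ge1$. Higher regularity persists on that domain. Take $\lambda=\min(\lambda_0,1/(8K_2))$. The constraint is propagated, as noted after \eqref{constraint}.

The difference of two solutions satisfies a linear system whose principal part is that of the first solution and whose lower-order coefficients are bounded. Diagonalizing it and integrating along characteristics gives the last assertion.
\end{proof}

\begin{lemma}\label{lem:unique}
Consider two $C^1$ solutions of \eqref{sys}. Suppose that one is defined on a trapezoid and the other on a trapezoid or on the core, and that each region has strictly outflowing sides for its own solution. If the solutions agree on the earliest time slice of the intersection of the two regions, then they agree on the whole intersection.
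\end{lemma}

\begin{proof}
The time slices of the intersection are shrinking intervals. Suppose that the solutions agree up to time $t_2$. By continuity, for a short time after $t_2$ both sides of the intersection are outflowing for the first solution. Its backward characteristics therefore stay in the intersection until they reach $t=t_2$. Integrating the equation for the difference along them, and using Gronwall's inequality, shows that the solutions agree slightly beyond $t_2$. The set of such times $t_2$ is also closed, which proves the lemma.
\end{proof}

\end{document}
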